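\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Abb}{\mathbb A}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Dbb}{\mathbb D}
\newcommand{\Nbb}{\mathbb N}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Qbb}{\mathbb Q}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\pl}{\mathfrak p}
\newcommand{\xx}{\mathbf x}
\newcommand{\hhat}{\hat h}
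\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Dynamical Manin--Mumford for curves in affine space]{The dynamical Manin--Mumford and Bogomolov problems for curves under regular polynomial endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a regular polynomial endomorphism of $\Abb^k$ of degree $d\geq2$ over $\Qbar$. We prove that a curve containing infinitely many preperiodic points, or a sequence of points whose canonical heights tend to zero, is preperiodic as soon as one of its points at infinity has asymptotic multiplicity less than $d^2$. Consequently, in every dimension, the dynamical Manin--Mumford and Bogomolov conjectures hold for all affine curves when $f$ lies in an explicit Zariski dense open subset of the parameter space. The proof attaches a valuation to the orbit of the curve. A volume argument shows that this valuation is totally invariant, and an auxiliary polynomial built from harmonic measure shows that its center is a closed point.
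\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

S.-W.~Zhang \cite{Zhang95,Zhang06} conjectured that a subvariety with a Zariski dense set of preperiodic points for a polarized endomorphism is preperiodic. This is the dynamical Manin--Mumford conjecture. The dynamical Bogomolov conjecture draws the same conclusion from a dense set of points of arbitrarily small canonical height. Abelian varieties give counterexamples, which have led to amended formulations \cite{GTZ,GT21}. Ghioca--Nguyen--Ye \cite{GNY18,GNY19} solved both problems for split maps of $(\Pbb^1)^k$, and Ji--Yap \cite{JiYap} obtained uniform versions. Gauthier and Y.~Zhang \cite{GZ} solved the analogous problem for H\'enon maps.

For split maps and for H\'enon maps, the subvariety carries two dynamical heights, and one can compare them. Such a comparison calls for measure rigidity theorems. Y.~Zhang \cite{YZ} recently proved theorems of this kind for regular polynomial endomorphisms of $\Abb^k$, by using the stable manifolds of Bedford--Jonsson \cite{BJ} to transfer information from the hyperplane at infinity to affine space. For a curve and a single endomorphism that does not split, however, there is only one height and one measure. In the plane, Dujardin--Favre--Ruggiero overcame this difficulty by a local analysis at infinity.

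\begin{thm}[Dujardin--Favre--Ruggiero \cite{DFR}]\label{thm:DFR}
Let $f$ be a regular polynomial endomorphism of $\Abb^2$ in characteristic zero, and let $C\subset\Abb^2$ be an irreducible curve containing infinitely many preperiodic points. If some point at infinity of $C$ is not eventually superattracting on the line at infinity, then $C$ is preperiodic.
\end{thm}

Their proof chooses a place where the point at infinity is repelling or parabolic, and identifies the curve with a stable manifold. In arbitrary dimension, Gauthier--Taflin \cite{GauthierTaflin} bound the number of preperiodic points of a general regular polynomial endomorphism on subvarieties of degree at most $\delta$, outside an exceptional hypersurface. Their set of maps and their hypersurface both depend on $\delta$. For related results on periodic curves in the plane, see Xie \cite{Xie} and Zhong \cite{Zhong}.

In this paper we treat curves of every degree in every dimension. Our method does not use the multipliers at infinity, and it allows superattracting points.

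\subsection{Main results}

Fix $k,d\geq2$. Let $\Poly^k_d$ be the space of \emph{regular} polynomial endomorphisms of $\Abb^k$ of degree $d$, that is, those extending to endomorphisms of $\Pbb^k$. Let $\Pi=\Pbb^k\setminus\Abb^k$, and let $f_\Pi$ be the restriction of $f$ to $\Pi$. The \emph{asymptotic multiplicity} of $y\in\Pi$ is
\[
   e(y):=\limsup_{n\to\infty}\ \mult_y(f_\Pi^n)^{1/n}\in[1,d^{k-1}],
\]
where $\mult$ is the local topological degree. If $y$ lands on a cycle of period $l$, then $e(y)^l$ is the local degree of $f_\Pi^l$ along that cycle. In particular, $e(y)=1$ if the cycle is not critical. We write $\hhat$ for the canonical height of $f$.

\begin{thm}\label{thm:main}
Let $f\in\Poly^k_d(\Qbar)$, and let $C\subset\Abb^k$ be an irreducible curve over $\Qbar$. Suppose that $e(y)<d^2$ for at least one point $y\in\overline C\cap\Pi$. Then the following are equivalent:
\begin{enumerate}
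\item $C$ is preperiodic;
\item $C$ contains infinitely many preperiodic points;
\item $C$ contains a sequence of distinct points whose canonical heights tend to $0$.
\end{enumerate}
\end{thm}

For most maps, every curve satisfies the hypothesis.

\begin{cor}\label{cor:main}
The conditions of Theorem~\ref{thm:main} are equivalent for every irreducible curve $C\subset\Abb^k$ over $\Qbar$ in each of the following cases:
\begin{enumerate}
\item $f\in\Vcal_{d,k}(\Qbar)$, where
\[
   \Vcal_{d,k}:=\Bigl\{f\in\Poly^k_d\ \Big|\ \max_{y\in\Pi}\mult_y(f_\Pi^n)<d^{2n}\text{ for some }n\geq1\Bigr\};
\]
this is a Zariski dense open subset of $\Poly^k_d$, defined over $\Qbb$;
\item $k=3$ and $f_\Pi$ has no totally invariant periodic cycle;
\item $k=2$.
\end{enumerate}
\end{cor}

Both statements follow from the next result, which makes no assumption at infinity. By the \emph{limit variety} of $C$ we mean
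\[
   \bigcap_{n\geq0}\overline{\textstyle\bigcup_{j\geq n}f^j(C)}^{\,\mathrm{Zar}}\subset\Pbb^k.
\]
Its irreducible components are permuted cyclically by $f$, and $f$ lifts to its normalization.

\begin{thm}\label{thm:structure}
Let $f\in\Poly^k_d(\Qbar)$, and let $C\subset\Abb^k$ be an irreducible curve that satisfies condition~(3) of Theorem~\ref{thm:main} and is not preperiodic. Let $X$ be the normalization of its limit variety. Then $\dim X\geq3$, and every branch of $C$ at infinity is eventually mapped to a branch centered on a totally invariant periodic cycle of $X$. Moreover, $e(y)\geq d^{\dim X-1}$ for every $y\in\overline C\cap\Pi$.
\end{thm}

We expect that no curve satisfies the hypotheses of Theorem~\ref{thm:structure}, but we do not prove this. The remaining obstacle is described in Remark~\ref{rem:obstacle}. We also do not treat curves inside $\Pi$, subvarieties of higher dimension, or maps with transcendental coefficients.

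\subsection{Strategy of the proof of Theorem~\ref{thm:structure}}

Let $x:\Gamma\to X$ parametrize the curve, put $x_n=f^n\circ x$, and fix a point $p\in\Gamma$ at infinity. The coordinates of $x_n$ are functions on $\Gamma$ of degree about $d^n$. We pass to the limit along an ultrafilter, and regard sequences of functions of degree $o(d^n)$ as constants. They form the \emph{slow field} $F_0$. The order of vanishing at $p$, divided by $d^n$, becomes a valuation $v$ that is trivial on $F_0$.

\smallskip
\noindent\textit{Step 1: Genericity over the slow field. See Section~\ref{sect:slow}.}
For almost every ultrafilter, the sequence $(x_n)$ is a generic point of $X$ over $F_0$. Otherwise we obtain an invariant family of proper subvarieties, one of which is preperiodic and contains an iterate of $C$. Thus $v$ is a valuation on $F_0(X)$.

\smallskip
\noindent\textit{Step 2: Total invariance. See Section~\ref{sect:total}.}
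The asymptotic mean of $v$ on polynomials does not increase under $f$. It decreases strictly unless $v$ is the only preimage of its image. Recurrence then shows that $v$ is totally invariant in this sense.

\smallskip
\noindent\textit{Step 3: Algebraicity of residues. See Section~\ref{sect:residue}.}
This is the main arithmetic step. For a rational function $R$ on $X$, we show that $R\circ x_n$ agrees at $p$, to an order comparable with $d^n$, with an algebraic function of bounded degree and of height $o(d^n)$. As $C$ has height zero, $R\circ x_n$ has little area in the region where the Green function is much larger than $d^{-n}$. Hence it is almost constant along Brownian paths crossing that region. We turn this into an algebraic relation by means of an auxiliary polynomial and the product formula.

\smallskip
By Steps 2 and 3, the center of $v$ is a totally invariant point. When $X$ is a surface, valuative dynamics gives a contradiction. This is done in Section~\ref{sect:proofs}.

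Several ingredients have precedents. Lemma~\ref{lem:harmonic} is the starting point of \cite{DFR}. Ultrapowers with rescaled heights are used in the theory of globally valued fields \cite{GVF}. The dimension argument in Step~1 is in the spirit of Pillay--Ziegler \cite{PZ}. Step~2 uses volumes of filtrations as in \cite{BC}, and the dynamical use of valuations goes back to Favre--Jonsson \cite{FJ}. Step~3 is related to Cantor's rationality theorem for functions of bounded characteristic \cite{Cantor} and to the algebraization theorems in \cite{BCL,Xie}, although it does not use them.

\subsection*{Conventions and organization of the paper}

Varieties are defined over $\Qbar$ unless another field is specified. We write $\omega$ for the Fubini--Study form on $\Pbb^1$ and $\Dbb_t$ for the disk of radius $t$. We use repeatedly that a finite surjective morphism from an irreducible variety to a normal one is universally open. Section~\ref{sect:height} collects the consequences of height zero. Sections~\ref{sect:slow}--\ref{sect:residue} carry out the three steps, and Section~\ref{sect:proofs} proves the main results.

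\section{Curves of height zero}\label{sect:height}

\subsection{Green functions and the standing assumptions}

Let $K$ be a totally imaginary number field over which the objects under consideration are defined. We enlarge it when necessary. Its places $\pl$ carry weights $n_\pl>0$ for which the product formula holds. We fix one complex place, denoted by $\infty$. The Green functions
\[
   G_{f,\pl}=\lim_{n\to\infty}d^{-n}\log^+\|f^n\|_\pl
\]
are nonnegative. Each differs from $\log^+\|\cdot\|_\pl$ by a bounded function, which is zero for almost all $\pl$. They define a nef adelic metric on $\Ocal(\Pi)$, whose height function is $\hhat$. The associated height of effective cycles is nonnegative and satisfies $\hhat(f_*V)=d^{\dim V+1}\hhat(V)$. On cycles of fixed dimension and degree, it differs from the Weil height of the Chow point by a bounded amount. We refer to \cite{Zhang95,CL} for these facts, and to \cite{Thuillier} for potential theory on Berkovich curves.

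\emph{Until the end of Section~\ref{sect:surface}, we assume that $C$ satisfies the hypotheses of Theorem~\ref{thm:structure}.} Replace $f$ by an iterate and $C$ by one of its images. We may then assume that $X$ is irreducible, of dimension $r\geq2$, and that $C$ lifts to $X$. We keep the notation $f$ and $\Pi$ on $X$. Thus $\Pi$ is an ample Cartier divisor and $f^*\Pi=d\Pi$.

Let $\Gamma$ be the smooth projective model of $C$, and let $x:\Gamma\to X$ be the natural map. Put
\[
   x_n:=f^n\circ x,\qquad C_n:=x_n(\Gamma),\qquad D:=x^*\Pi=\sum_i m_ip_i.
\]
Every tail of the sequence $(C_n)$ is Zariski dense in $X$. We fix one of the points $p_i$, call it $p$, and write $m_p$ for its multiplicity in $D$.

Put $G_\pl:=G_{f,\pl}\circ x$, with value $+\infty$ at the $p_i$, and $G:=G_\infty$. Let $\Lcal$ be the line bundle $\Ocal_\Gamma(D)$ with the adelic metric $\|1_D\|_\pl=e^{-G_\pl}$. Its curvature $\mu_\pl$ satisfies $\ddc G_\pl=\mu_\pl-\delta_D$.

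\begin{lem}\label{lem:harmonic}
We have $\Lcal^2=0$. The points $x(p_i)$ are preperiodic, and $\mu_\pl$ is supported on $\{G_\pl=0\}$ for every $\pl$.
\end{lem}

\begin{proof}
We repeat the argument of \cite{DFR}. Zhang's inequality \cite[Theorem~1.10]{Zhang95} gives $\Lcal^2=0$. Computing this number with the section $1_D$, we get
\[
   0=\sum_im_i\hhat(x(p_i))+\sum_\pl n_\pl\int G_\pl\,d\mu_\pl.
\]
All terms are nonnegative, so they all vanish.
\end{proof}

Fix a linear form $\ell$ on $\Abb^k$ that vanishes at none of the finitely many points $x_n(p_i)$. The polar divisor of $\ell\circ x_n$ is then exactly $d^nD$.

\subsection{An area bound and a Jensen inequality}

Let $R\in K(X)$, and write $R=P_0/P_1$ with polynomials $P_0,P_1$ of degree at most $\delta$. For each $n$ such that $P_1\circ x_n\neq0$, we have a morphism $R_n:=R\circ x_n:\Gamma\to\Pbb^1$. Equip $\Ocal_{\Pbb^1}(1)$ with the Fubini--Study metric at the archimedean places and the standard metric at the others. Let $h\geq0$ be the associated height. We denote the pullback of this adelic line bundle under $R_n$ by $\Hcal_n$, and its curvature by $\beta_{n,\pl}$. In particular, $\beta_{n,\infty}=R_n^*\omega$.

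\begin{lem}\label{lem:area}
There is a constant $c_R$, independent of $n$, such that
\[
   \sum_im_i\,h(R_n(p_i))+\sum_\pl n_\pl\int G_\pl\,d\beta_{n,\pl}\leq c_R.
\]
\end{lem}

\begin{proof}
The left side is $\Lcal\cdot\Hcal_n$, computed with the section $1_D$. There are constants $c_\pl$, almost all zero, such that
\[
   \log\|(P_0,P_1)\|_\pl\leq\delta G_{f,\pl}+c_\pl.
\]
View $P_0\circ x_n$ and $P_1\circ x_n$ as sections of $\delta d^n\Lcal$. Their divisor of common zeros, with the nonnegative Green functions
\[
   \delta d^nG_\pl+c_\pl-\log\|(P_0,P_1)\circ x_n\|_\pl,
\]
is an effective adelic divisor. It represents $\delta d^n\Lcal-\Hcal_n$, twisted by the constants $c_\pl$. Since $\Lcal$ is nef and $\Lcal^2=0$, we obtain $\Lcal\cdot\Hcal_n\leq\deg D\sum_\pl n_\pl c_\pl$.
\end{proof}

Let $a>0$. Call a Borel subset of $\{G=a\}\subset\Gamma(\Cbb)$ \emph{large} if its harmonic measure in $\{G>a\}$, seen from each of the points $p_i$, is at least $1/2$.

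\begin{lem}\label{lem:jensen}
There is a constant $\Lambda_R\geq1$, independent of $n$, with the following property. Let $0\leq N'\leq N$ and $N''\geq0$ be integers, and let $Q$ be a section of $N'\Hcal_n+N''\Lcal$ over $K$. Suppose that $\|Q\|_\pl\leq1$ at the finite places, that $\|Q\|_\pl\leq e^{3N}$ at the archimedean places, and that $\|Q\|_\infty\leq e^{-\Lambda_RN}$ on a large subset of $\{G=a\}$. Then the order of $Q$ at $p$, as a section, satisfies
\[
   \ord_pQ\geq N/a.
\]
\end{lem}

\begin{proof}
We may assume $Q\neq0$. Let $m:=\min_i\ord_{p_i}(Q)/m_i$, and let $p_*$ be a point where the minimum is attained. Put $\varphi_\pl:=\log\|Q\|_\pl+mG_\pl$. This function is finite and continuous at $p_*$. By Lemma~\ref{lem:harmonic}, on $\{G_\pl>0\}$ we have
\[
   \ddc\varphi_\pl=\delta_{\divi Q-mD}-N'\beta_{n,\pl}\geq-N\beta_{n,\pl}.
\]
The Green function with pole $p_*$ of any subdomain of $\{G_\pl>0\}$ is at most $G_\pl$. The Poisson--Jensen formula on $\{G_\pl>0\}$ therefore gives
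\[
   \varphi_\pl(p_*)\leq\log\sup\|Q\|_\pl+N\int G_\pl\,d\beta_{n,\pl}.
\]
At the place $\infty$ we apply it on $\{G>a\}$ instead, and get
\[
   \varphi_\infty(p_*)\leq-\tfrac12\Lambda_RN+3N+ma+N\int G\,d\beta_{n,\infty}.
\]
The $\Qbb$-section $Q\otimes1_D^{-m}$ has neither a zero nor a pole at $p_*$, and $p_*$ has height zero for $\Lcal$. The product formula gives
\[
   \sum_\pl n_\pl\varphi_\pl(p_*)=-N'h(R_n(p_*)).
\]
Summing the local inequalities and using Lemma~\ref{lem:area}, we find $ma\geq(\Lambda_R/2-c)N$, where $c$ depends only on $c_R$ and $K$. Take $\Lambda_R=2c+2$. Since $\ord_pQ\geq m$, the lemma follows.
\end{proof}

\section{Genericity over the slow field}\label{sect:slow}

\subsection{The slow field and the limit valuation}

Let $\Omega$ be the compact space of nonprincipal ultrafilters on $\Nbb$. The map $n\mapsto n+1$ induces a continuous map $\sigma:\Omega\to\Omega$. We fix a $\sigma$-invariant Radon probability measure on $\Omega$. The words ``almost every $\Ucal$'' refer to this measure. For a fixed $\Ucal\in\Omega$, the words ``for most $n$'' mean for all $n$ in a set belonging to $\Ucal$.

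Fix $\Ucal$. In the ultrapower of the field $\Qbar(\Gamma)$ along $\Ucal$, define
\begin{align*}
   F_1&:=\bigl\{(a_n)\mid\lim\nolimits_\Ucal d^{-n}\deg a_n<\infty\bigr\},\\
   F_0&:=\bigl\{(a_n)\mid\lim\nolimits_\Ucal d^{-n}\deg a_n=0\bigr\}.
\end{align*}
These are fields containing $\Qbar$. We call $F_0$ the \emph{slow field}. It is algebraically closed in $F_1$, because the degree of a root of a monic polynomial is at most the sum of the degrees of the coefficients. Since $|\ord_pa|\leq\deg a$ for $a\neq0$, the formula
\[
   v\bigl((a_n)\bigr):=\lim\nolimits_\Ucal\frac{\ord_pa_n}{m_pd^n}
\]
defines a real valuation on $F_1$ that is trivial on $F_0$.

The sequence $(x_n)$ defines a point $\xx\in X(F_1)$. We add a superscript $\Ucal$ when the ultrafilter varies. Shifting sequences identifies $F_i^{\sigma\Ucal}$ with $F_i^\Ucal$ for $i=0,1$. Under this identification,
\begin{equation}\label{eq:shift}
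   \xx^{\sigma\Ucal}=f(\xx^\Ucal),\qquad v^{\sigma\Ucal}=d^{-1}v^\Ucal.
\end{equation}

We shall use the following \emph{diagonal principle}. If $E_1,E_2,\ldots$ belong to $\Ucal$, then there are integers $s(n)$, tending to infinity along $\Ucal$, such that $n\in E_{s(n)}$ for most $n$. Indeed, one can take the largest $s\leq n$ such that $n\in E_s$.

\subsection{Absence of slow relations}

\begin{prop}\label{prop:generic}
For almost every $\Ucal$, the point $\xx$ lies on no proper subvariety of $X_{F_0}$.
\end{prop}

\begin{proof}
\textbf{Step 1: A periodic family.}
Let $V\subset X_{F_0}$ be the smallest subvariety containing $\xx$. It is geometrically irreducible, since $F_0$ is algebraically closed in $F_1$. Embed $X$ by a multiple of $\Pi$, and write $V_b$ for the cycle with Chow point $b$. Let $\Bcal^\Ucal$ be the smallest subvariety over $\Qbar$ containing the Chow point of $V$.

For a fixed subvariety $\Bcal$ of a Chow variety, consider the condition that $\xx\in V_b$ for some $b\in\Bcal(F_0)$. By the diagonal principle, it is equivalent to the following: for every $\varepsilon>0$ and most $n$, there is $b_n:\Gamma\to\Bcal$ of degree at most $\varepsilon d^n$ with $x_n\in V_{b_n}$. This is a closed condition on $\Ucal$. These countably many conditions determine $\Bcal^\Ucal$: minimize first the dimension of the cycles, then their degree, and then $\Bcal$. Hence $\Ucal\mapsto\Bcal^\Ucal$ is a Borel map with countably many values. By \eqref{eq:shift}, $\Bcal^{\sigma\Ucal}$ is determined by $\Bcal^\Ucal$. Poincar\'e recurrence shows that $j\mapsto\Bcal^{\sigma^j\Ucal}$ is periodic for almost every $\Ucal$.

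Fix such an ultrafilter and a period $l$. Put $\Bcal=\Bcal^\Ucal$, $q=d^l$, and $m=\dim V$. The variety $f^l(V)$ is again a generic member of $\Bcal$. Comparing degrees and taking closures, we obtain a surjective map $g:\Bcal\to\Bcal$ with Zariski closed graph such that
\[
   f^l_*V_b=q^mV_{g(b)}\qquad(b\in\Bcal).
\]
Let $I=\{(y,b)\in X\times\Bcal\mid y\in V_b\}$, and denote its fibers over $X$ by $I_y$. The variety $I$ is irreducible. Its image in $X$ is $f^l$-invariant and contains $C_n$ for most $n$, so it equals $X$. We suppose that $m<r$ and derive a contradiction.

\smallskip
\textbf{Step 2: Members through a point.}
For large $t$, a general member of $\Bcal$ is determined by $t$ general points on it. Thus $\bigcup_bV_b^t\subset X^t$ has dimension $\dim\Bcal+tm$. It is invariant under the polarized map $f^l\times\cdots\times f^l$, which therefore has degree $q^{\dim\Bcal+tm}$ on it. This degree also equals $q^{tm}\deg g$. Hence $\deg g=q^{\dim\Bcal}$, and $f^l\times g$ has degree $q^{\dim I}$ on $I$.

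Let $(y',b')\in I$ be general, and suppose that $(y,b_1)$ and $(y,b_2)$ are two of its preimages. Then $f^l$ is \'etale at $y$ and $V_{b'}$ is smooth at $y'$. The irreducible varieties $V_{b_1}$ and $V_{b_2}$ thus have the same germ at $y$, so $b_1=b_2$. It follows that $q^{\dim I}\leq q^r$. Consequently, $I\to X$ is generically finite, and $g:I_y\to I_{f^l(y)}$ is bijective for general $y$.

In fact,
\begin{equation}\label{eq:surj}
   g:I_y\longrightarrow I_{f^l(y)}\quad\text{is surjective for every geometric point }y.
\end{equation}
To see this, consider the map $(y,b)\mapsto(y,g(b))$ from $I$ to $\{(y,b')\mid f^l(y)\in V_{b'}\}$. Its image is closed and contains the fibers over general points of $X$. Since $f^l$ is universally open, each component of the target dominates $I$, and hence $X$. This proves \eqref{eq:surj}. In particular, the open set $X^\circ:=\{y\mid I_y\text{ is finite}\}$ satisfies $f^l(X^\circ)\subset X^\circ$.

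\smallskip
\textbf{Step 3: A preperiodic member.}
For most $n$ we have $b_n\in I_{x_n}$, where $b_n:\Gamma\to\Bcal$ has degree $o(d^n)$. Choose $n_0$ such that $C_{n_0}$ meets $X^\circ$ and $n\equiv n_0\pmod l$ for most $n$. By \eqref{eq:surj}, we can write $b_n=g^{(n-n_0)/l}(b)$ with $b$ in the finite set $I_{x_{n_0}}$. We may take the same $b$ for most $n$.

By the projection formula, $g$ multiplies the height of a Chow point over the function field $\Qbar(\Gamma)$ by $q$. The height of $b$ is therefore $d^{n_0-n}\deg b_n$, which tends to zero along $\Ucal$. Hence $b\in\Bcal(\Qbar)$, and $C_{n_0}\subset V_b$.

Since $I$ is finite over $X^\circ$, there is a constant $c$ such that $\hhat(V_{b'})\leq c\,\hhat(y)+c$ for all $y\in X^\circ(\Qbar)$ and $b'\in I_y$. Applying this to the iterates of $(y,b)$ gives $\hhat(V_b)\leq c\,\hhat(y)$ for $y\in C_{n_0}\cap X^\circ$. This set contains points of arbitrarily small height, so $\hhat(V_b)=0$. By Northcott's theorem, the orbit of $b$ under $g$ is finite. The curves $C_n$, $n\geq n_0$, then lie in a finite union of proper subvarieties of $X$, a contradiction.
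\end{proof}

\section{Total invariance of the limit valuation}\label{sect:total}

By Proposition~\ref{prop:generic}, for almost every $\Ucal$, evaluation at $\xx$ embeds $F_0(X)$ in $F_1$. From now on we regard $v$ as a valuation on $F_0(X)$. Equation~\eqref{eq:shift} becomes
\begin{equation}\label{eq:push}
   v^{\sigma\Ucal}(P)=d^{-1}v^\Ucal(f^*P).
\end{equation}

\begin{prop}\label{prop:total}
For almost every $\Ucal$, the restriction of $v$ to $f^*F_0(X)$ has no extension to $F_0(X)$ other than $v$.
\end{prop}

\begin{proof}
Put $A_N:=H^0(X,N\Pi)\otimes F_0$. If $P\in A_N$, the function $P(x_n)$ has degree at most $Nd^n\deg D+o(d^n)$. Hence
\begin{equation}\label{eq:growth}
   |v(P)|\leq N\deg D\qquad(P\in A_N\setminus\{0\}).
\end{equation}

Let $u$ be a minimum of finitely many valuations on $F_0(X)$ that are trivial on $F_0$. The sets $\{u\geq t\}$ form a filtration of $A_N$ by vector subspaces. Define
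\[
   \Sigma_N(u):=\max\Bigl\{\sum\nolimits_ju(e_j)\ \Big|\ (e_j)\text{ is a basis of }A_N\Bigr\}.
\]
The maximum is attained on every basis adapted to the filtration. By \eqref{eq:growth}, the quantity
\[
   S(\Ucal):=\limsup_{N\to\infty}N^{-r-1}\Sigma_N(v^\Ucal)
\]
is finite. It is a measurable function of $\Ucal$. Indeed, a basis is given by an invertible matrix with entries in $F_0$, so $\Sigma_N(v^\Ucal)\geq t$ is a closed condition by the diagonal principle. We shall prove that $S(\Ucal)\geq S(\sigma\Ucal)$, with strict inequality when the extension is not unique. Poincar\'e recurrence then gives the proposition.

Let $v'$ be the minimum of all extensions of $v|_{f^*F_0(X)}$ to $F_0(X)$, so that $v'\leq v$. There is $c>0$ such that each extension $u$ satisfies
\begin{equation}\label{eq:growth2}
   |u(P)|\leq cN\qquad(P\in A_N\setminus\{0\}).
\end{equation}
The lower bound holds because the ring $\bigoplus_NA_N$ is finitely generated. For the upper bound, note that the norm of $P$ belongs to $f^*A_{d^{r-1}N}$. Its valuation is the sum of the numbers $u(P)$ over all extensions, with positive integer multiplicities. The upper bound thus follows from the lower bound and \eqref{eq:growth}.

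Choose a basis $b_1,\ldots,b_{d^r}\in A_{N_0}$ of $F_0(X)$ over $f^*F_0(X)$. Let $(e_j)$ be a basis of $A_N$ adapted to $v^{\sigma\Ucal}$. The elements $b_if^*e_j$ are linearly independent, and they span a subspace of codimension $O(N^{r-1})$ in $A_{dN+N_0}$. By \eqref{eq:push},
\[
   v'(b_if^*e_j)\geq d\,v^{\sigma\Ucal}(e_j)-cN_0.
\]
Completing them to a basis and using \eqref{eq:growth2}, we obtain
\begin{equation}\label{eq:mono}
   \Sigma_{dN+N_0}(v')\geq d^{r+1}\Sigma_N(v^{\sigma\Ucal})-O(N^r).
\end{equation}
As $v\geq v'$, this proves $S(\Ucal)\geq S(\sigma\Ucal)$.

Suppose now that there is an extension $u\neq v$. Some rational function has smaller value for $u$ than for $v$. Using a norm, we may write it with a denominator in $f^*F_0(X)$ and a numerator $P$ in some $A_{N_1}$. Then $u(P)<v(P)$. After replacing $P$ by a power, we have $v(P)-u(P)\geq2c+1$. Given a large $N$, put $j=\lfloor N/(N_1+1)\rfloor$. By \eqref{eq:growth2}, we have $v-v'\geq j$ on the nonzero elements of the subspace $P^jA_j\subset A_N$.

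Two filtrations of a finite-dimensional space have a common adapted basis. Choose one for $v$ and $v'$ on $A_N$. On the span of those basis vectors for which $v-v'<j$, the same inequality holds for all nonzero elements. This span meets $P^jA_j$ trivially. Therefore
\[
   \Sigma_N(v)-\Sigma_N(v')\geq j\dim A_j\geq c'N^{r+1}
\]
for some $c'>0$ and all large $N$. With \eqref{eq:mono}, this gives $S(\Ucal)>S(\sigma\Ucal)$.
\end{proof}

\section{Algebraicity of residues}\label{sect:residue}

In this section, $\Ucal$ is any ultrafilter satisfying the conclusion of Proposition~\ref{prop:generic}. As $v$ is trivial on $F_0$, this field embeds in the residue field of $v$.

\begin{prop}\label{prop:residue}
Let $R\in\Qbar(X)$ satisfy $v(R)\geq0$. Then the residue of $R$ is algebraic over $F_0$.
\end{prop}

We fix $R$, which we may suppose nonconstant and defined over $K$. We work with two scales
\begin{equation}\label{eq:scales}
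   L=d^{n-s},\qquad M=d^{n-s'},\qquad s<s'.
\end{equation}
The integer $s$ will be fixed, whereas $s'$ will be arbitrarily large.

\subsection{Covering a level set of the Green function}

The following lemma takes place in $\Gamma(\Cbb)$. It covers a large part of the graph of $R_n$ above $\{G=1/L\}$ by only $O(M)$ thin boxes. It is essential that the constant $c_1$ does not depend on their thickness $\eta$.

\begin{lem}\label{lem:cover}
There is $c_1>0$ with the following property. For every $\eta>0$, there is $s$ such that, for all sufficiently large $s'$ and for most $n$, one can find at most $c_1M$ pairs $(\psi,z)$ satisfying:
\begin{enumerate}
\item $z\in\Pbb^1(\Cbb)$, the map $\psi:\Dbb_2\to\Gamma(\Cbb)$ is holomorphic, and $MG\circ\psi\leq c_1$;
\item the set of points $y\in\{G=1/L\}$ such that $y\in\psi(\Dbb_1)$ and $\dist(R_n(y),z)\leq\eta$ for at least one pair is large.
\end{enumerate}
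\end{lem}

\begin{proof}
Below, $c$ denotes constants independent of $\eta,s,s',n$ and of the auxiliary parameters. Put $w:=\ell\circ x_{n-s'}:\Gamma\to\Pbb^1$. Its polar divisor is $MD$. By Riemann--Hurwitz, the sum of its local degrees over its critical set $E$ is at most $cM$. We may assume $M\geq2$, so that $E$ contains the poles. Lemma~\ref{lem:area}, applied to $\ell$, gives
\begin{equation}\label{eq:time}
   \int G\,w^*\omega\leq c.
\end{equation}
Fix $\rho>0$ such that $|\ell|>\rho$ implies $G_{f,\infty}>1$. Then $G>1/M$ on $\{|w|>\rho\}$.

Let $B_t$ be Brownian motion on the Riemann sphere, started at $\infty$. Almost surely it has exactly $M\deg D$ continuous lifts under $w$. Let $\gamma_t$ be one of these, chosen uniformly. Then $\gamma_t$ is Brownian motion for the conformal metric $w^*\omega$, started at $p_i$ with probability $m_i/\deg D$. For $a\geq0$, let $\tau_a$ be the first time at which $G(\gamma_t)\leq a$. By Lemma~\ref{lem:harmonic}, the Green function of this process, killed at $\tau_a$, is a fixed multiple of $(G-a)^+$. Let $t_0$ be the first time at which $|B_t|=2\rho$. Then $t_0<\tau_{1/L}\leq\tau_0$.

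We impose seven conditions on the path. The parameters are chosen in order, so that each condition excludes a set of probability at most $1/(20\deg D)$.

\smallskip
(a) \emph{We have $\tau_0\leq T$.} By \eqref{eq:time}, the expectation of $\tau_0$ is bounded. So a sufficiently large constant $T$ will do.

\smallskip
(b) \emph{We have $t_0\geq t_1$}, for a sufficiently small constant $t_1>0$.

\smallskip
(c) \emph{On $[t_1,T]$, the path stays at distance greater than $10\varepsilon$ from $E$}, for the metric $w^*\omega$. Let $\mathfrak a$ be the area measure of this metric, normalized to have mass one. Every point is joined to a nearest point of $E$ by a geodesic. Hence the $t$-neighborhood of $E$ has $\mathfrak a$-measure at most $ct^2$. Let $u$ equal $1$ within distance $10\varepsilon$ of $E$, vanish beyond distance $\sqrt\varepsilon$, and be affine in the logarithm of the distance in between. Then
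\[
   \int(u^2+|\nabla u|^2)\,d\mathfrak a\leq\frac{c}{\log(1/\varepsilon)}.
\]
For the process with initial law $\mathfrak a$, the probability of hitting $\{u=1\}$ before time $T$ is at most $ce^T$ times the square root of this integral. This is the usual bound of a hitting probability by a capacity; see \cite[\S4.2]{FOT}. The law of $\gamma_{t_1}$ is at most $c(t_1)\mathfrak a$, since the lift is uniform. By the Markov property, a sufficiently small constant $\varepsilon$ will do.

\smallskip
Fix a finite cover of the sphere by open disks $U$ of radius $\varepsilon$. Write $3U$ and $4U$ for the concentric dilates. We take $\varepsilon$ so small that $4U\subset\{|z|>\rho\}$ whenever $U$ meets $\{|z|=2\rho\}$.

\smallskip
(d) \emph{The path $B|_{[t_0,T]}$ can be cut into at most $J$ consecutive pieces, each contained in a disk of the cover.} A sufficiently large constant $J$ will do. We choose the pieces and the disks in terms of $B$ alone.

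\smallskip
Call a component of $w^{-1}(4U)$ that is disjoint from $E$ a \emph{sheet}. It is mapped isomorphically onto $4U$. By (c), the lift of each piece lies in a sheet. Conditionally on $B$, the lift of a given piece lies in a given sheet above its disk with probability $1/(M\deg D)$.

\smallskip
(e) \emph{In each of the sheets used by the path, $MG\leq\lambda$ above $3U$.} The function $G$ is nonnegative and subharmonic on each sheet. By the mean value inequality and \eqref{eq:time}, at most $cM/(\lambda\varepsilon^2)$ sheets above a given disk violate the bound. So the excluded probability is at most $cJ/(\lambda\varepsilon^2)$. We take for $\lambda$ a sufficiently large power of $d$.

\smallskip
None of the constants chosen so far depends on $\eta$, $s$, or $s'$. For the last two conditions, put
\[
   \alpha_j:=\lim\nolimits_\Ucal\ d^{j-n}\int_{\{G>d^{j-n}\}}R_n^*\omega\qquad(j\geq0).
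\]
Since $\sum_jd^{j-n}\mathbf 1_{\{G>d^{j-n}\}}\leq2G$, Lemma~\ref{lem:area} shows that
\begin{equation}\label{eq:alpha}
   \sum_{j\geq0}\alpha_j<\infty.
\end{equation}

\smallskip
(f) \emph{In the first sheet used by the path, the oscillation of $R_n$ above $U$ is at most $\eta/2$.} The sheets above the first disk are disjoint and contained in $\{G>1/M\}$. The expected $R_n^*\omega$-area of the first sheet is thus at most $\alpha_{s'}+o(1)$. By Montel's theorem, a holomorphic map from a disk to the sphere with sufficiently small area has small oscillation on a smaller disk. In view of \eqref{eq:alpha}, it suffices to take $s'$ large.

\smallskip
(g) \emph{The oscillation of $R_n(\gamma_t)$ on $[\tau_{\lambda/M},\tau_{1/L}]$ is at most $\eta/2$.} The process $R_n(\gamma_t)$ is a time change of Brownian motion on the sphere. The expected time that elapses for it on this interval is a fixed multiple of
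\begin{align*}
   \int\bigl[(G-1/L)^+-(G-\lambda/M)^+\bigr]R_n^*\omega
   &\leq\int_{\{G>1/L\}}\min(G,\lambda/M)\,R_n^*\omega\\
   &\leq d\sum_{j\geq s}\alpha_j+o(1).
\end{align*}
The last inequality uses only the finitely many indices $s\leq j\leq s'+\log_d\lambda$. By \eqref{eq:alpha}, it suffices to take $s$ large in terms of $\eta$, independently of $s'$.

\smallskip
A chain of sheets is determined by its first sheet and by the sequence of disks, since the intersection of two of the disks $4U$ is connected. There are therefore $O(M)$ chains of length at most $J$, with a constant independent of $\eta,s,s',n$. To each chain that occurs for a path satisfying (a)--(g), attach a pair $(\psi,z)$ as follows. The map $\psi$ parametrizes the part of one of its sheets above $3U$, in such a way that $\psi(\Dbb_1)$ contains the part above $U$. The point $z$ is the value of $R_n$ at the center of the first sheet. We do this for each of the at most $J$ sheets of the chain. (Such a parametrization exists, after replacing $3U$ throughout by a slightly larger dilate if necessary.) Assertion~(1) follows from (e).

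For such a path, (e) gives $\tau_{\lambda/M}\leq t_0$. By (f) and (g), the exit point $\gamma_{\tau_{1/L}}$ belongs to the set in assertion~(2). This happens with probability at least $1-1/(2\deg D)$. It therefore has probability at least $1/2$ conditionally on starting at any given $p_i$.
\end{proof}

\subsection{The auxiliary polynomial}

\begin{proof}[Proof of Proposition~\ref{prop:residue}]
We may assume $v(R)=0$. Replacing $R$ by $1/R$ if necessary, we may also assume that $R_n$ is regular at $p$ for most $n$. Put $\Lambda:=\Lambda_R+2$. We shall choose $\eta$ in terms of $\Lambda$ and $c_1$. Let $s,s',n$ then be as in Lemma~\ref{lem:cover}. Once these are fixed, we let an integer $N$ tend to infinity.

\smallskip
\textbf{Step 1: Construction.}
Consider the binary forms
\[
   \Phi=\sum_{j=0}^Na_jZ_0^jZ_1^{N-j},\qquad a_j\in H^0(\Gamma_K,NM\Lcal),
\]
such that $\sup\|a_j\|_\pl\leq1$ at the finite places and $\sup\|a_j\|_\pl\leq e^N$ at the archimedean places. The space $H^0(\Gamma_K,NM\Lcal)$ has dimension $NM\deg D+O(1)$. Since $\Lcal^2=0$, its arithmetic Euler characteristic is $o(N^2)$ by the arithmetic Hilbert--Samuel theorem \cite[Theorem~1.7]{Zhang95}. Minkowski's theorem gives at least $\exp(N^2M/2)$ choices for each $a_j$ when $N$ is large. So there are at least
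\begin{equation}\label{eq:count}
   \exp(N^3M/2)
\end{equation}
such forms.

Let $(\psi,z)$ be one of the pairs of Lemma~\ref{lem:cover}. Choose unitary coordinates in which $z=[0:1]$, and view the $a_j$ as rational functions on $\Gamma$. Since $MG\circ\psi\leq c_1$, the function
\[
   \Phi(\psi(\zeta);Z,1)=\sum_{i,j}\phi_{ij}\zeta^iZ^j
\]
is holomorphic and bounded by $e^{(c_1+2)N}$ on $\Dbb_2\times\Dbb_1$. Hence $|\phi_{ij}|\leq2^{-i}e^{(c_1+2)N}$. Put $\Lambda':=\Lambda+c_1+3$. On $\Dbb_1\times\Dbb_{10\eta}$, the terms outside the range
\[
   i\leq2\Lambda'N,\qquad j\leq\frac{\Lambda'N}{\log(1/(10\eta))}
\]
contribute $O(e^{-(\Lambda+1)N})$.

Classify the forms according to the values of the coefficients in this range, to precision $e^{-(\Lambda+1)N}$, for all pairs $(\psi,z)$. For large $N$, the logarithm of the number of classes is at most an absolute constant times
\[
   \frac{c_1\Lambda'^3}{\log(1/(10\eta))}\,N^3M.
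\]
We fix $\eta<1/100$ so small that there are fewer classes than the number \eqref{eq:count}. The difference of two forms in the same class is a nonzero form, again denoted by $\Phi$. Its coefficients have norm at most $1$ at the finite places and at most $2e^N$ at the archimedean places. For every pair $(\psi,z)$, it satisfies
\begin{equation}\label{eq:small}
   |\Phi(\psi(\zeta);Z,1)|\leq e^{-\Lambda N}\qquad(|\zeta|<1,\ |Z|<10\eta)
\end{equation}
in the corresponding unitary coordinates.

\smallskip
\textbf{Step 2: Vanishing at $p$.}
Return to the original coordinates on $\Pbb^1$, and put $\tau:=1/\log(1/\eta)$. For $0\leq t\leq N$, let $Q_t$ be the pullback of $\frac1{t!}\partial_{Z_0}^t\Phi$ to the graph of $R_n$. It is a section of $(N-t)\Hcal_n+NM\Lcal$. Its norm is at most $1$ at the finite places and at most $e^{3N}$ at the archimedean places. If $t\leq\tau N$, then \eqref{eq:small} and Cauchy's inequality on a disk of radius $\eta$ give
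\[
   \|Q_t\|_\infty\leq2^N\eta^{-t}e^{-\Lambda N}\leq e^{-\Lambda_RN}
\]
on the large set of Lemma~\ref{lem:cover}. Lemma~\ref{lem:jensen}, with $a=1/L$, yields
\begin{equation}\label{eq:vanish}
   \ord_pQ_t\geq NL\qquad(0\leq t\leq\tau N).
\end{equation}

Extend $\ord_p$ to an algebraic closure of $\Qbar(\Gamma)$. In a local trivialization at $p$, we have
\[
   \Phi(Z,1)=\sum_tQ_t\,(Z-R_n)^t,
\]
where $R_n$ and all $Q_t$ are regular at $p$. Consequently,
\[
   \min_t\ord_pQ_t=\min_j\ord_pa_j\leq NM\deg D\leq NL/2,
\]
provided that $s'$ is large. The minimum of $\ord_pQ_t+tL/3$ is thus less than $NL$. By \eqref{eq:vanish}, it is attained only at indices $t>\tau N$. The Newton polygon shows that $\Phi(Z,1)$ has more than $\tau N$ roots $\xi$, counted with multiplicity, such that
\[
   \ord_p(\xi-R_n)>L/3.
\]
We call these roots \emph{close}.

\smallskip
\textbf{Step 3: A factor of bounded degree.}
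For a nonzero polynomial over $\Qbar(\Gamma)$, let $H$ denote the degree of the map from $\Gamma$ to projective space defined by its coefficients. By Gauss's lemma, $H$ is additive under products. Moreover, $H(\Phi(Z,1))\leq NM\deg D$. By averaging over the irreducible factors of $\Phi(Z,1)$, we find one, say $\Psi$, whose number $\nu$ of close roots satisfies
\begin{equation}\label{eq:factor}
   \nu\geq\frac\tau2\Bigl(\deg\Psi+\frac{H(\Psi)}{M\deg D}\Bigr).
\end{equation}
Normalize $\Psi$ so that its coefficients are regular at $p$ and one of them equals $1$. Its discriminant is nonzero and vanishes at $p$ to order at most $2H(\Psi)\deg\Psi$. On the other hand, this order is the sum, over ordered pairs of distinct roots, of the valuations of their chordal distances. These terms are nonnegative, and each pair of close roots contributes at least $L/3$. Using \eqref{eq:factor}, we get
\[
   \nu(\nu-1)\frac L3\leq2H(\Psi)\deg\Psi\leq\frac{8\nu^2M\deg D}{\tau^2}.
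\]
When $s'$ is large, this forces $\nu=1$. Hence
\begin{equation}\label{eq:final}
   \deg\Psi\leq\frac2\tau,\qquad H(\Psi)\leq\frac{2\deg D}{\tau}\,d^{n-s'},\qquad\ord_p\Psi(R_n)\geq\frac{d^{n-s}}3.
\end{equation}

The constants $\tau$ and $s$ do not depend on $s'$. For every large $s'$, we have found a normalized polynomial satisfying \eqref{eq:final} for most $n$. Each of its coefficients has degree at most $H(\Psi)$ on $\Gamma$. The diagonal principle now gives a nonzero $\Psi\in F_0[Z]$ with
\[
   v(\Psi(R))\geq\frac{d^{-s}}{3m_p}>0.
\]
Thus the residue of $R$ is a root of $\Psi$.
\end{proof}

\section{Proofs of the main results}\label{sect:proofs}

\subsection{The center of the valuation}

Fix $\Ucal$ such that Propositions~\ref{prop:generic} and~\ref{prop:total} hold for all $\sigma^j\Ucal$, $j\geq0$.

\begin{prop}\label{prop:center}
The forward orbit of $x(p)$ contains a totally invariant periodic cycle of $X$.
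\end{prop}

\begin{proof}
Let $z_j$ be the center of $v^{\sigma^j\Ucal}$ on $X_{F_0}$. By \eqref{eq:push}, $f(z_j)=z_{j+1}$. The residue field of $z_j$ is generated over $F_0$ by residues of elements of $\Qbar(X)$. By Proposition~\ref{prop:residue}, $z_j$ is therefore a closed point.

Since $X_{F_0}$ is normal and $f$ is finite, every point above $z_{j+1}$ is the center of an extension of the restriction of $v^{\sigma^j\Ucal}$ to $f^*F_0(X)$. Proposition~\ref{prop:total} gives $f^{-1}(z_{j+1})=\{z_j\}$. The number of geometric points of $z_j$ does not increase with $j$, so it is eventually constant. For large $j$, the geometric points of $z_j$ thus belong to
\[
   Z:=\bigl\{y\in X\mid f^{-1}(f^{i+1}(y))=\{f^i(y)\}\text{ for every }i\geq0\bigr\}.
\]

Since $f$ is finite and universally open, the cardinality of its fibers is lower semicontinuous. Hence $Z$ is a closed subvariety defined over $\Qbar$. It is forward invariant, and $f$ is injective on it. If its dimension were $m>0$, it would have a periodic component of dimension $m$. On that component, an iterate $f^l$ would have degree $d^{lm}>1$, which is impossible. So $Z$ is finite, and it is a union of totally invariant cycles.

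For large $j$, the center $z_j$ is consequently a point of $Z(\Qbar)$. The valuation $v^{\sigma^j\Ucal}$ is positive on generators of the ideal of this point in an affine chart. This means that $x_{n+j}(p)=z_j$ for most $n$.
\end{proof}

\subsection{The case of a surface}\label{sect:surface}

We use two results on a finite noninvertible self-map $g$ of a germ of a normal complex surface.
\begin{itemize}
\item By Gignac--Ruggiero \cite[Theorem~B]{GR}, the space of normalized centered valuations contains a point, a closed interval, or a circle on which $g$ acts as a homeomorphism, and which attracts every quasimonomial valuation. A circle occurs only at a cusp singularity.
\item By Favre \cite[Theorem~B]{Favre}, if $g$ ramifies along a curve, then the germ is klt. In particular, it is not a cusp.
\end{itemize}
Thus, when $g$ ramifies along a curve, every recurrent quasimonomial valuation is periodic.

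\begin{prop}\label{prop:surface}
We have $r\geq3$.
\end{prop}

\begin{proof}
Suppose that $r=2$. Put $K_j:=(f^j)^*\Qbar(X)$. Let $\kappa_j$ and $\Delta_j$ be the residue field and the value group of $v|_{K_j}$.

\smallskip
\textbf{Step 1: Total ramification.}
As $X$ is a surface, $\kappa_0$ is either $\Qbar$ or the function field of a curve. By Proposition~\ref{prop:residue}, the composita $F_0\kappa_j$ form a decreasing sequence of finite extensions of $F_0$. They are therefore equal for $j\geq j_0$.

Fix $j\geq j_0$. Let $y\in K_j$ satisfy $v(y)\geq0$, and let $\chi$ be its characteristic polynomial over $K_{j+1}$. This is also its characteristic polynomial for the extension $F_0K_j/F_0K_{j+1}$. By Proposition~\ref{prop:total}, $v$ is the only extension of its restriction in the latter extension. Hence $\chi$ has $v$-integral coefficients, and its reduction is a power of the minimal polynomial of the residue $\bar y$ over the residue field of $F_0K_{j+1}$. That field contains $\bar y$, by the choice of $j_0$. So $\bar\chi=(T-\bar y)^{d^2}$, and $\bar y\in\kappa_{j+1}$.

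We have shown that $\kappa_j=\kappa_{j+1}$, and that the valuation ring of $K_j$ is integral over that of $K_{j+1}$. The second statement means that the valuation extends uniquely from $K_{j+1}$ to $K_j$. There is no defect in residue characteristic zero, so
\begin{equation}\label{eq:index}
   [\Delta_j:\Delta_{j+1}]=d^2\qquad(j\geq j_0).
\end{equation}

\smallskip
\textbf{Step 2: Rational rank one.}
Since $v(\ell\circ f^j)=-d^j$, we have $d^j\in\Delta_j$. Suppose that $\Delta_0\subset\Qbb$. Then \eqref{eq:index} gives $\Delta_j=d^{2(j-j_0)}\Delta_{j_0}$ for $j\geq j_0$. It follows that $\Delta_{j_0}$ contains $\Zbb[1/d]$. Such a subgroup of $\Qbb$ is $d$-divisible, which contradicts \eqref{eq:index}.

\smallskip
\textbf{Step 3: Rational rank two.}
For almost every $\Ucal$, the restriction of $v$ to $\Qbar(X)$ therefore has rational rank two. On a suitable smooth model of $X$, it is monomial in local coordinates $u_1,u_2$ at a closed point $o$, and $v(u_1)/v(u_2)$ is irrational. There are only countably many such charts. By Poincar\'e recurrence, we may choose $\Ucal$ so that $v$ is recurrent within its chart. Its center on $X$ then lies on the totally invariant cycle of Proposition~\ref{prop:center}. This cycle lies on $\Pi$, along which $f$ ramifies. By the two results recalled above, $v$ is periodic up to scaling. As $v(\ell\circ f^l)=d^lv(\ell)$, there is $l\geq1$ such that $v\circ(f^l)^*=qv$ on $\Qbar(X)$, where $q=d^l$. Thus
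\begin{equation}\label{eq:monomial}
   u_i\circ f^l=\epsilon_iu_i^q,\qquad v(\epsilon_i)=0\qquad(i=1,2).
\end{equation}

Blowing up the center of $v$ replaces $u_1,u_2$ by Laurent monomials in them, and preserves the form of \eqref{eq:monomial}. The local rings at the successive centers exhaust the valuation ring. We may therefore assume that $\epsilon_1$ and $\epsilon_2$ are units at $o$.

For most $n$, the lift of the branch of $x_n$ at $p$ is centered at $o$. Choose one such integer $n_0$, with $n\equiv n_0\pmod l$ for most $n$. By \eqref{eq:monomial}, for all $j\geq0$ and $i=1,2$,
\[
   \ord_p(u_i\circ x_{n_0+jl})=q^j\ord_p(u_i\circ x_{n_0}).
\]
Hence $v(u_1)/v(u_2)$ is rational, a contradiction.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:structure}}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The statement is unaffected by the reductions of Section~\ref{sect:height}, and $p$ was an arbitrary point at infinity of $\Gamma$. Propositions~\ref{prop:center} and~\ref{prop:surface} thus give everything except the bound on $e$.

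Let $z\in X$ be a point of the totally invariant cycle in the orbit of $x(p)$, and let $y\in\Pbb^k$ be its image. Choose a component $E$ of the divisor $\Pi\subset X$ through $z$. As $f$ permutes the components of this divisor, some iterate $f^l$ fixes both $E$ and $z$. The map $f^{lj}|_E$ has degree $d^{lj(r-1)}$. Since $z$ is its own unique preimage, all preimages of a general point of $E$ close to $z$ are close to $z$.

The finite map $E\to\Pbb^k$ has fibers of cardinality at most some constant $c$. The images of these preimages give
\[
   \mult_y(f_\Pi^{lj})\geq d^{lj(r-1)}/c.
\]
Letting $j\to\infty$, we obtain $e(y)\geq d^{r-1}$. Since $e$ is constant along forward orbits, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication $(1)\Rightarrow(2)$ follows from the density of periodic points of a polarized endomorphism \cite{Fakhruddin}. The implication $(2)\Rightarrow(3)$ holds because preperiodic points have height zero. If $(3)$ holds and $(1)$ fails, Theorem~\ref{thm:structure} gives $e(y)\geq d^2$ at every point of $\overline C\cap\Pi$, contrary to the hypothesis.
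\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Local degrees are multiplicative under composition. So $e<d^2$ on all of $\Pi$ when $f\in\Vcal_{d,k}$, and Theorem~\ref{thm:main} applies. By upper semicontinuity of the local degree and properness of $\Pi$, the set $\Vcal_{d,k}$ is a union of Zariski open sets defined over $\Qbb$.

To see that it is nonempty, take a rational map $g$ of $\Pbb^1$ of degree $d$ with no periodic critical point. An orbit meets each critical point at most once, so the local degrees of the iterates of $g$ are bounded by a constant $c$. The $(k-1)$-st symmetric power of $g$ is an endomorphism of $\Pbb^{k-1}$ of degree $d$. Its iterates have local degrees at most $(k-1)!\,c^{k-1}$. Any homogeneous lift of it belongs to $\Vcal_{d,k}$. This proves~(1).

For~(2), only the implication $(3)\Rightarrow(1)$ of Theorem~\ref{thm:main} needs proof. The points at infinity of the curve are preperiodic by Lemma~\ref{lem:harmonic}. On $\Pi\simeq\Pbb^2$, a preperiodic point has $e\geq d^2$ only if it lands on a totally invariant cycle. Finally, (3) holds because $e\leq d$ when $k=2$.
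\end{proof}

\begin{rem}\label{rem:obstacle}
Propositions~\ref{prop:generic}, \ref{prop:total}, and~\ref{prop:residue} hold without any hypothesis at infinity. What we lack at a totally invariant point of a variety of dimension at least three is a substitute for the valuative results used in Section~\ref{sect:surface}. In particular, we do not know that the recurrent valuation $v$ is quasimonomial and periodic.
\end{rem}

\end{document}
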